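\documentclass[a4paper]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\op}{\operatorname}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\rr}{\mathbf{r}}
\newcommand{\Ag}{A\langle g\rangle}

\begin{document}

\title[The Tsen--Lang theorem over rings]{On unimodular zeros of forms and the Tsen--Lang theorem over rings}
\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass[2020]{11E76, 14G05 (13C10, 13J15, 14M22)}
\keywords{Tsen--Lang theorem, forms of higher degree, unimodular zeros, Birch rank, henselian pairs}

\begin{abstract}
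Over the function field of an $n$-dimensional variety over an algebraically closed field, a form of degree $d$ in more than $d^n$ variables has a nontrivial zero. We prove a version of this theorem for the coordinate ring, in characteristic $0$ or greater than $d$. Over any affine algebra of dimension $n$, a nonsingular form of degree $d\geq 2$ in at least $d^n+(n+2)^{c_d}(d-1)^n$ variables has a unimodular zero, and unimodular zeros lift from all quotient rings. For fixed $d$ this number of variables is asymptotically optimal. In particular, smooth families of hypersurfaces of this size over an affine variety have sections which are defined everywhere. The method also applies to systems of equations of large Birch rank over more general noetherian rings.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $A$ be the coordinate ring of an affine variety of dimension $n$ over an algebraically closed field. By the theorem of Tsen \cite{tsen} and Lang \cite{lang}, a form of degree $d$ over $A$ in more than $d^n$ variables has a nontrivial zero. This paper is about the existence of a \emph{unimodular} zero, i.e., one whose coordinates generate the unit ideal. In geometric terms, the Tsen--Lang theorem gives a rational section of a family of hypersurfaces, and we ask for a section without points of indeterminacy. Such points appear as soon as $n\geq 2$. For arbitrary forms they cannot be avoided, however large the number of variables is, cf.~Example~\ref{ex:singular}. So the count of coefficients which proves the Tsen--Lang theorem, and which applies to all forms alike, cannot answer the question. The natural hypothesis is that the form is \emph{nonsingular}: at every geometric point of $\op{Spec}A$, its partial derivatives have no common nontrivial zero. For a linear form on a projective module, the question is then answered by Serre's splitting theorem \cite{serre}, applied to the kernel. The aim here is to answer it in every degree, with a number of variables asymptotic to that of Tsen and Lang.

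\subsection{Existence and lifting results}

The main result is the following, cf.~Theorem~\ref{thm:forms}. The ring $A$ does not have to be regular, or even reduced.

\begin{theorem}
\label{thm:main}
For every $d\geq 2$ there is a constant $c_d$ with the following property. Let $k$ be an algebraically closed field in which $d!$ is invertible, and let $A$ be a finitely generated $k$-algebra of dimension at most $n$, or a localization of such an algebra. Let $f$ be a nonsingular form of degree $d$ on a projective $A$-module $\mathscr{P}$ of rank
\[
N\geq N(d,n):=d^n+(n+2)^{c_d}(d-1)^n.
\]
\begin{enumerate}
\item The form $f$ has a unimodular zero. More generally, the equation $f(y)=a$ has a unimodular solution $y\in\mathscr{P}$ for every $a\in A$.
\item For every ideal $I\subseteq A$, every unimodular solution of $f(y)=a$ over $A/I$ lifts to a unimodular solution over $A$.
\end{enumerate}
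\end{theorem}

\begin{remark}
There are nonsingular forms in $d^n$ variables without any nontrivial zero, cf.~Example~\ref{ex:sharp}. For fixed $d$, the least number of variables which works in the theorem is therefore $(1+o(1))\,d^n$ as $n\to\infty$. I do not prove that $N>d^n$ is enough. The constant $c_d$ is effective but large, and no claim of optimality is made for fixed $n$ and growing $d$.
\end{remark}

Some geometric consequences are collected in the next statement, cf.~Propositions~\ref{prop:sections} and \ref{prop:homotopy}. A splitting result for isotropic summands of higher rank is given in Proposition~\ref{prop:summand}.

\begin{corollary}
Let $k$ and $A$ be as in Theorem~\ref{thm:main}, and put $X=\op{Spec}A$.
\begin{enumerate}
\item If $N\geq N(d,n)$, then every smooth family of hypersurfaces of degree $d$ in the projectivization of a vector bundle of rank $N$ on $X$ has a section. A section over a closed subscheme extends to $X$ if and only if its tautological line bundle extends to $X$.
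\item If $N\geq N(d,n+1)$, then any two unimodular zeros of a nonsingular form of degree $d$ and rank $N$ are the values at $t=0$ and $t=1$ of a unimodular zero over $A[t]$.
\end{enumerate}
\end{corollary}

The proof is an induction which involves systems of inhomogeneous equations, and rings which are not finitely generated. It gives the following more general theorem. The terminology is explained in Section~\ref{sec:prelims}; the rank of a system is a version of the codimension of the singular locus used by Birch \cite{birch}.

\begin{theorem}
\label{thm:systems}
Let $A$ be a noetherian ring of dimension $\delta<\infty$ which contains an infinite field in which $d!$ is invertible. Assume that the residue fields at all primes of $A$ are strongly $C_n$. Let $F$ be a system of $r\geq 1$ polynomials of degrees at most $d$ over $A$, of which $s$ have degree $d$. If
\[
\op{rk}F\geq \binom{s+1}{2}d^n+(r+\delta+1)^{c_d}(d-1)^n,
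\]
then $F$ has a smooth zero over $A$, and every smooth zero over a quotient of $A$ lifts to a smooth zero over $A$.
\end{theorem}

Let me describe the earlier work. For quadratic forms over rings there are the splitting and cancellation theorems of Roy \cite{roy}, and Mah\'e's bounds for sums of squares \cite{mahe}. Panin's theorem \cite{panin} that rationally isotropic quadratic spaces are locally isotropic gives the exact bound $N>2^n$ for the local rings of smooth varieties in characteristic $0$. In higher degree and over smooth curves, weak and strong approximation for hypersurfaces of low degree follow from rational simple connectedness and its affine analogue, cf.~Hassett \cite{hassett} and Chen--Zhu \cite{chenzhu}. Their bounds for $n=1$ are much better than ours. Over fields, Bik, Draisma and Snowden \cite{bds} strengthened Brauer's theorem \cite{brauer} by proving Zariski density of the zeros of systems of high strength. For $d\geq 3$ and $n\geq 2$, I do not know of an earlier bound which guarantees a unimodular zero, even for cubic forms over the local rings of a smooth surface.

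The argument runs as follows. The Tsen--Lang theorem gives a zero $v$ of $f$ over some localization $A_g$. Noetherian induction gives a solution $\tau$ modulo $g$, and hence over the henselization $A^h$ along $g$. We compare the two over $A^h[1/g]$, by finding a zero $w$ such that $f$ is linear on both lines $w+tv$ and $\tau+tw$. This is possible by induction, because $A^h[1/g]$ has smaller Krull dimension than $A$, while its residue fields are still algebraic over those of $A$. Linearity of $f$ on a line of given isotropic direction is a condition of lower degree. So a second induction lets us approximate first $w$, and then $\tau$, by points over $A_g$, and the result glues to a solution over $A$. The conditions on $w$ contain only one equation of degree $d$, which is why the leading term $d^n$ survives.

Several ingredients are familiar. Trading an equation of top degree for many equations of lower degree goes back to Brauer \cite{brauer}, cf.~also \cite{wooley}. Making an equation linear in one variable is the basis of the unirationality constructions in \cite{hmp,bds}. The restriction to a diagonal in Proposition~\ref{prop:polar} is Birch's device \cite{birch}. Approximation and gluing over rings like $A^h[1/g]$ are standard in the study of torsors, cf.~\cite{bc}.

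\subsection{Structure of the paper}
Section~\ref{sec:prelims} fixes the terminology and proves the lemmas on general position and henselian pairs. Section~\ref{sec:polars} estimates the rank of systems of polars and uses lines to remove one equation. The main induction is carried out in Section~\ref{sec:induction}. The theorems above, their consequences and the examples follow in Section~\ref{sec:theorems}. The constants produced by the induction are estimated in Appendix~\ref{sec:constants}.

\section{Preliminaries on systems of polynomials and henselian pairs}
\label{sec:prelims}

From now on, we fix integers $d\geq 2$ and $n\geq 0$, and an infinite field $k$ in which $d!$ is invertible. All rings are noetherian $k$-algebras. The zero ring has dimension $-1$, and the empty set has codimension $\infty$.

\subsection{The rings under consideration}

\begin{definition}
A field is \emph{strongly $C_n$} if any forms of positive degrees $d_1,\dots,d_r$ in more than $\sum d_i^n$ variables have a common nontrivial zero. A ring $A$ is \emph{of class $(\delta,n)$} if $\dim A\leq\delta$ and the residue field $\kappa(\mathfrak{p})$ is strongly $C_n$ for every prime $\mathfrak{p}$ of $A$.
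\end{definition}

We use the Tsen--Lang theorem in the following form, cf.~\cite{tsen,lang}. Algebraically closed fields are strongly $C_0$. If $K$ is strongly $C_n$, then so is every algebraic extension of $K$, and $K(t)$ is strongly $C_{n+1}$. The last two statements follow by expanding the unknowns in a basis over $K$, respectively in powers of $t$. In particular, the rings in Theorem~\ref{thm:main} are of class $(n,n)$. Quotients and localizations of a ring of class $(\delta,n)$ are again of class $(\delta,n)$.

\subsection{General position}

For a constructible subset $Z\subseteq\Aff^N_A$, we write $\op{codim}Z$ for the minimum of the codimensions of the fibers $Z_x\subseteq\Aff^N_{\kappa(x)}$, where $x\in\op{Spec}A$. A vector $y\in A^N$ \emph{avoids} $Z$ if the image of the corresponding section is disjoint from $Z$. We use the same words over any $A$-algebra, with $Z$ replaced by its preimage.

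For an $N\times r$-matrix $S$ over $A$, let $Z+S\Aff^r$ be the image of $Z\times\Aff^r$ under $(y,z)\mapsto y+Sz$. It is constructible, and its codimension is at least $\op{codim}Z-r$. For a single column $v$ we write $Z+\Aff^1v$.

\begin{lemma}
\label{lem:position}
Let $\dim A\leq\delta$, and let $Z\subseteq\Aff^N_A$ be constructible with $\op{codim}Z>\delta$. Then some $c\in k^N$ avoids $Z$.
\end{lemma}

\begin{proof}
We use induction on $N$, under the weaker assumption that
\begin{equation}
\label{eq:position}
\op{codim}Z_x>\dim\overline{\{x\}}\qquad\text{for all }x\in\op{Spec}A.
\end{equation}
For $N=0$, this says that $Z$ is empty. Let $N>0$, and call $x$ critical if $\op{codim}Z_x=\dim\overline{\{x\}}+1$. The set $X_j$ of points with $\op{codim}Z_x=j$ is constructible, so it contains the generic points of its closure. By \eqref{eq:position}, this closure has dimension at most $j-1$. A critical point in $X_j$ is therefore one of these generic points, and there are only finitely many critical points.

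As $k$ is infinite, there is $c_1\in k$ such that the hyperplane $y_1=c_1$ contains no irreducible component of $\overline{Z_x}$ for any critical $x$. On passing to this hyperplane, the codimension of $Z_x$ does not drop at the critical points, and drops by at most one at the others. So \eqref{eq:position} is preserved.
\end{proof}

\subsection{Systems and their rank}

A \emph{system} over $A$ is a finite list $F=(f_1,\dots,f_r)$ of polynomials in $A[y_1,\dots,y_N]$, together with integers $1\leq d_i\leq d$ such that $\deg f_i\leq d_i$. We call $d_i$ the degree of $f_i$, and the homogeneous part $\bar f_i$ of degree $d_i$ its \emph{leading form}. Put $\bar F=(\bar f_1,\dots,\bar f_r)$. The \emph{type} of $F$ is $\rr=(r_1,\dots,r_d)$, where $r_e$ is the number of members of degree $e$, and we write $|\rr|=\sum r_e=r$. The concatenation of two systems is denoted by $F\cup G$.

Let $\op{Sing}F\subseteq\Aff^N_A$ be the closed set where the Jacobian matrix of $F$ has rank less than $r$. A zero $y\in A^N$ of $F$ is \emph{smooth} if it avoids $\op{Sing}F$. Equivalently, the Jacobian matrix at $y$ has a right inverse over $A$.

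\begin{definition}
Over an algebraically closed field, the \emph{rank} of a form $h$ is the codimension of $\{\nabla h=0\}$ in $\Aff^N$. The rank $\op{rk}F$ of a system is the minimum of the ranks of the forms
\[
\sum_{d_i=e}\lambda_i\bar f_i,
\]
taken over all degrees $e$ and all nonzero tuples of scalars $(\lambda_i)_{d_i=e}$. The rank of a system over a ring is the minimum of its ranks at all geometric points.
\end{definition}

Thus the zero form has rank $0$, and a nonzero linear form has rank $\infty$. A form of degree at least $2$ has rank at most $N$, with equality if it is nonsingular. The rank of a system depends only on its leading forms. It does not decrease under base change or on passing to a subsystem.

\begin{lemma}
\label{lem:cone}
Let $V$ be a finite-dimensional vector space over an algebraically closed field, and let $V'\subseteq V$ be a linear subspace. Let $p$ be a tuple of polynomials of degree at most $e$ on $V$, and let $\bar p$ be the tuple of their homogeneous parts of degree $e$. Then
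\[
\op{codim}_V\{p=0\}\geq\op{codim}_{V'}\bigl(V'\cap\{\bar p=0\}\bigr).
\]
\end{lemma}

\begin{proof}
The case $e=0$ is trivial. For $e\geq 1$, intersecting the projective closure of $\{p=0\}$ with the hyperplane at infinity shows that $\dim\{p=0\}\leq\dim\{\bar p=0\}$. Every component of the cone $\{\bar p=0\}$ contains the origin. So its dimension drops by at most $\op{codim}V'$ when it is intersected with $V'$.
\end{proof}

\begin{lemma}
\label{lem:sing}
A system $F$ with $r$ members satisfies $\op{codim}\op{Sing}F\geq\op{rk}F-r$.
\end{lemma}

\begin{proof}
We may work over an algebraically closed field. For $\lambda\in\mathbb{P}^{r-1}$, let $e$ be the largest $d_i$ with $\lambda_i\neq 0$. The part of degree $e-1$ of $\sum\lambda_i\nabla f_i$ is the gradient of $\sum_{d_i=e}\lambda_i\bar f_i$. By Lemma~\ref{lem:cone}, the zero set of $\sum\lambda_i\nabla f_i$ has codimension at least $\op{rk}F$. The union of these sets over all $\lambda$ is $\op{Sing}F$.
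\end{proof}

\subsection{Henselian pairs}
\label{sec:hensel}

For $g\in A$, let $A^h$ be the henselization of the pair $(A,gA)$. We recall the following facts, cf.~\cite[More on Algebra]{stacks} and \cite{elkik}. The ring $A^h$ is noetherian and is a filtered colimit of \'etale $A$-algebras. We have $A/g^mA=A^h/g^mA^h$ for all $m$, and $g$ lies in the Jacobson radical of $A^h$. Every $A/gA$-point of a smooth affine $A^h$-scheme lifts to an $A^h$-point. We put
\[
\Ag:=A^h[1/g].
\]
This is a topological ring, in which the images of the ideals $g^mA^h$ form a basis of neighbourhoods of $0$. The image of $A_g=A[1/g]$ is dense in it. A point of $\Ag^N$ is called a \emph{limit} of points of a certain kind if each of its neighbourhoods contains (the image of) such a point. If $\Ag=0$, this just means that such points exist.

\begin{lemma}
\label{lem:class}
If $A$ is of class $(\delta,n)$ with $\delta\geq 0$, then $\Ag$ is of class $(\delta-1,n)$. For any $A$, the natural map $A\to A_g\times_{\Ag}A^h$ is an isomorphism.
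\end{lemma}

\begin{proof}
Since $A^h$ is a filtered colimit of \'etale algebras, its residue fields are algebraic over those of $A$, and the nonempty fibers of $\op{Spec}A^h\to\op{Spec}A$ have dimension $0$. So $A^h$ is of class $(\delta,n)$. All its maximal ideals contain $g$, which gives the first claim.

The kernel and the cokernel of $A\to A_g$ are $g$-power torsion modules. They are therefore unchanged by the flat base change to $A^h$. This gives the second claim.
\end{proof}

The following is the implicit function theorem for $\Ag$.

\begin{lemma}
\label{lem:newton}
Let $G(u,y)$ be a tuple of $r$ polynomials over $\Ag$ in two sets of variables. Let $y_0$ be a smooth zero of $G(u_0,-)$, and let $S$ be a right inverse of its Jacobian matrix at $y_0$. Let $\Omega$ be a neighbourhood of $0$ in $\Ag^r$. Then for every $u$ close enough to $u_0$, there is $z\in\Omega$ such that $y_0+Sz$ is a smooth zero of $G(u,-)$.
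\end{lemma}

\begin{proof}
We may assume $u_0=0$. Then $G(u,y_0+Sz)=z+Q(u,z)$, where the entries of $Q$ lie in the ideal $(u)+(z)^2$. Choose $e$ such that the coefficients of $g^eQ$ come from $A^h$, and let $m>e$. Put $u=g^{m+e+1}u'$, where $u'$ has entries in $A^h$, and $z=g^mz'$. After division by $g^m$, the equations take the form
\[
z'+gH(z')=0,
\]
where $H$ has coefficients in $A^h$. These equations are \'etale at the solution $z'=0$ modulo $g$, so they have a solution over $A^h$. For large $m$ we get $z\in\Omega$. The determinant of $\partial_yG(u,y_0+Sz)\,S$ then lies in the image of $1+gA^h$, so it is a unit and the zero is smooth.
\end{proof}

\begin{lemma}
\label{lem:perturb}
Let $\dim A\leq\delta$. Let $F$ be a system with $r$ members over $\Ag$, and let $Z\subseteq\Aff^N_{\Ag}$ be constructible with $\op{codim}Z>\delta+r$. Then every smooth zero $\tau$ of $F$ over $\Ag$ is a limit of smooth zeros over $\Ag$ which avoid $Z$.
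\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:newton} to $F(y+u)$. For all small $u$, it gives a smooth zero $\tau+u+Sz$ of $F$ close to $\tau$. This zero avoids $Z$ provided that $u$ avoids $Z'=(Z-\tau)+S\Aff^r$. We have $\op{codim}Z'>\delta\geq\dim\Ag$. By Lemma~\ref{lem:position}, applied to $g^{-m}Z'$, we can take $u=g^mc$ with $c\in k^N$ and $m$ arbitrarily large.
\end{proof}

The last lemma turns approximation into lifting. For a subset $U$ of a scheme $Y$, we denote by $U(A)$ the set of $A$-points of $Y$ whose image lies in $U$.

\begin{lemma}
\label{lem:glue}
Let $Y\subseteq\Aff^{N}_A$ be a closed subscheme, let $Y^\circ\subseteq Y$ be an open subscheme which is smooth over $A$, and let $U\subseteq Y^\circ$ be a subset. Assume that for every quotient $A'$ of $A$ and every minimal prime $\mathfrak{p}$ of $A'$, there is $g_0\in A'\setminus\mathfrak{p}$ with the following property: for all $g\in g_0A'$, every point of $Y^\circ(A'\langle g\rangle)$ is a limit of points of $U(A'_g)$. Then $U(A)\to U(A/I)$ is surjective for every ideal $I\subseteq A$.
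\end{lemma}

Note that the case $I=A$ says that $U(A)$ is not empty.

\begin{proof}
By noetherian induction, we may assume that the conclusion holds for all quotients of $A$ by nonzero ideals. Let $\bar y\in U(A/I)$. If $I$ is nilpotent, then $\bar y$ lifts because $Y^\circ$ is smooth. Otherwise, some minimal prime $\mathfrak{p}$ of $A$ does not contain $I$. Take the corresponding $g_0$, and choose $g\in g_0I\setminus\mathfrak{p}$.

By the induction hypothesis, $\bar y$ lifts to $U(A/gA)$. This point is a closed subscheme of $Y$ contained in $Y^\circ$, so it lies in a principal open subset of $Y$ contained in $Y^\circ$. Hence it lifts further to some $\tau\in Y^\circ(A^h)$.

Choose $m\geq 1$ such that $g^m$ annihilates the $g$-power torsion of $A^h$. Then $g^mA^h$ injects into $\Ag$. By assumption, there are $y_1\in U(A_g)$ and $y_2\in\tau+g^m(A^h)^{N}$ with the same image in $\Ag^{N}$. The values at $y_2$ of the equations of $Y$ lie in $g^mA^h$ and vanish in $\Ag$. So they vanish, and $y_2\in Y(A^h)$. By Lemma~\ref{lem:class}, the points $y_1$ and $y_2$ come from a point $y\in Y(A)$. It agrees with $y_1$ over $A_g$ and with $\tau$ modulo $g$. Therefore it belongs to $U(A)$ and lifts $\bar y$.
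\end{proof}

\section{Polars and lines}
\label{sec:polars}

All auxiliary systems in the induction are made from the Taylor coefficients of a given system. We first show that forming them costs little rank. Then we explain how a zero of $\bar F$ is used to remove one equation of top degree from $F$.

\subsection{The rank of a system of polars}

For a system $F$ and a vector $a$, write
\[
f_i(a+y)=\sum_{e=0}^{d_i}f_{i,a}^{(e)}(y),
\]
where $f_{i,a}^{(e)}$ is homogeneous of degree $e$ in $y$. The extreme terms are $f_i(a)$ and $\bar f_i(y)$. The remaining terms form the \emph{system of polars}
\[
\op{Pol}_aF:=\bigl(f_{i,a}^{(e)}\bigr)_{1\leq i\leq r,\ 1\leq e<d_i}.
\]
If $F$ has type $\rr$, then $\op{Pol}_aF$ has the type $\partial\rr$ given by $(\partial\rr)_e=\sum_{j>e}r_j$.

\begin{proposition}
\label{prop:polar}
Let $b\geq b'\geq 1$ be integers, and let $F$ and $G$ be systems of rank at least $b$ over $A$. Assume that $G\cup\op{Pol}_aF$ has at most $R$ members. Then the set of points $a\in\Aff^N_A$ with
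\[
\op{rk}(G\cup\op{Pol}_aF)<b'
\]
is closed and has codimension at least $b-b'-R$. If $F=\bar F$, this set is stable under multiplication by nonzero scalars.
\end{proposition}

\begin{proof}
We treat each degree $e$ separately. The combinations of the leading forms of degree $e$ are
\[
h(a,y)=\sum_{\deg g_j=e}\mu_j\bar g_j(y)+\sum_{d_i>e}\lambda_if_{i,a}^{(e)}(y),
\]
where $[\mu:\lambda]$ runs through a projective space $\mathbb{P}$ of dimension less than $R$. Let $\Sigma\subseteq\mathbb{P}\times\Aff^N\times\Aff^N$ be defined by $\nabla_yh(a,y)=0$. If $e\geq 2$, the fiber of $\Sigma$ over $([\mu:\lambda],a)$ is a cone. If $e=1$, it is $\Aff^N$ over a closed set and empty elsewhere. In both cases, the fiber has codimension less than $b'$ precisely over a closed subset of $\mathbb{P}\times\Aff^N$. The set $E$ which we have to consider is the projection of this subset to $\Aff^N$, so it is closed.

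To estimate its dimension, we work over an algebraically closed field. We claim that for fixed $[\mu:\lambda]$, the equations $\nabla_yh=0$ define a set of codimension at least $b$ in the space $\Aff^{2N}$ of pairs $(a,y)$. For $\lambda=0$, this follows from $\op{rk}G\geq b$. Otherwise, let $D>e$ be the largest $d_i$ with $\lambda_i\neq 0$, and put $q=\sum_{d_i=D}\lambda_i\bar f_i$. As a polynomial in $(a,y)$, the gradient $\nabla_yh$ has degree at most $D-1$. Its part of degree $D-1$ is $\nabla_yq_a^{(e)}(y)$, which consists of the terms of degree $e-1$ in $y$ of $(\nabla q)(a+y)$. On the diagonal $a=y$, it becomes
\[
\binom{D-1}{e-1}\nabla q(y).
\]
The binomial coefficient is invertible and $\op{rk}q\geq b$. So the claim follows from Lemma~\ref{lem:cone}.

It follows that $\dim\Sigma\leq R+2N-b$. The fibers of $\Sigma$ over the points of $E$ have dimension at least $N-b'$. Hence $\dim E\leq N-(b-b'-R)$.

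The last assertion holds because $\bar f_{i,ca}^{(e)}=c^{d_i-e}\bar f_{i,a}^{(e)}$.
\end{proof}

\subsection{Removing an equation of top degree}
\label{sec:remove}

Let $F$ be a system of type $\rr$ whose largest degree $D$ is at least $2$. We number its members so that $d_1=D$. For a vector $v\in A^N$, write
\[
f_i(y+tv)=\sum_{j=0}^{d_i-1}f_{i,j}(y)\,t^j+\bar f_i(v)\,t^{d_i}.
\]
We give $f_{i,j}$ the degree $d_i-j$. Its leading form is then $\bar f_{i,v}^{(d_i-j)}$, and its coefficients are polynomials in $v$.

\begin{definition}
The system $F_v$ consists of the polynomials $f_{i,j}$ with $0\leq j<d_i$, except that $f_{1,0}$ is omitted and $f_{1,1}$ is replaced by $f_{1,1}-1$.
\end{definition}

Let $\mathbf{e}_D$ be the type of a single polynomial of degree $D$, and put
\[
\rr':=\rr+\partial\rr-\mathbf{e}_D,\qquad \rr'':=\rr+2\,\partial\rr.
\]
The type $\rr'$ has one member of degree $D$ fewer than $\rr$, and $\rr''$ has as many as $\rr$. Neither has members of higher degree.

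\begin{lemma}
\label{lem:line}
The system $F_v$ has type $\rr'$, and $\op{rk}F_v\geq\op{rk}(\bar F\cup\op{Pol}_v\bar F)$. If $\bar F(v)=0$, then $y$ is a zero of $F_v$ if and only if
\[
F(y+tv)=(f_1(y)+t,0,\dots,0)
\]
as polynomials in $t$. In that case $y-f_1(y)v$ is a zero of $F$. It avoids a constructible set $Z$ if $y$ avoids $Z+\Aff^1v$.
\end{lemma}

\begin{proof}
The leading forms of $F_v$ are the members of $\bar F\cup\op{Pol}_v\bar F$ other than $\bar f_1$. This gives the type and the rank. The description of the zeros restates the definition, and the remaining claims follow on substituting $t=-f_1(y)$.
\end{proof}

The zeros of $F$ obtained from a single direction $v$ are special. To reach a given zero $\tau$, we insert an intermediate direction $w$.

\begin{proposition}
\label{prop:chain}
Let $v,\tau\in A^N$ satisfy $\bar F(v)=0$ and $F(\tau)=0$. There is a system $H$ of type $\rr''$, with leading forms $\bar F\cup\op{Pol}_v\bar F\cup\op{Pol}_\tau F$, such that every smooth zero $w$ of $H$ has the following properties.
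\begin{enumerate}
\item We have $\bar F(w)=0$, and $w$ is a smooth zero of $(\bar F)_v$.
\item The vector $\tau$ is a smooth zero of $F_w$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $H$ be obtained from $\bar F\cup\op{Pol}_v\bar F\cup\op{Pol}_\tau F$ by subtracting $1$ from each of the two members $\bar f_{1,v}^{(D-1)}$ and $f_{1,\tau}^{(1)}$. Comparing coefficients of $t$, we see that $w$ is a zero of $H$ if and only if
\[
\bar F(w+tv)=(t,0,\dots,0)\qquad\text{and}\qquad F(\tau+tw)=(t,0,\dots,0).
\]
Both $\bar F$ and $(\bar F)_v$ are subsystems of $H$. A smooth zero of a system is a smooth zero of each subsystem, so (1) holds. By Lemma~\ref{lem:line}, the second identity shows that $\tau$ is a zero of $F_w$.

It remains to prove that this zero is smooth. Consider the linear map
\[
\Phi\colon A^N\to\prod_{i=1}^rA[t]_{<d_i},\qquad \xi\mapsto\bigl(\nabla f_i(\tau+tw)\cdot\xi\bigr)_i.
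\]
The members of $\bar F\cup\op{Pol}_\tau F$ are the coefficients of $t,\dots,t^{d_i}$ in $f_i(\tau+ty)$. Their derivative at $y=w$ is thus $t\Phi$. Since $w$ is a smooth zero of $H$, the map $\Phi$ is surjective. On the other hand, the derivative at $y=\tau$ of the coefficients of $1,t,\dots,t^{d_i-1}$ in $f_i(y+tw)$ is $\Phi$. The Jacobian matrix of $F_w$ at $\tau$ is therefore $\Phi$ with one row omitted, and it is surjective too.
\end{proof}

\section{On lifting and approximation of zeros}
\label{sec:induction}

We can now run the induction. The pairs $(\rr,\delta)$ are ordered lexicographically according to the triple $(D,r_D,\delta)$, where $D$ is the largest degree in $\rr$. If $D\geq 2$, then both $(\rr',\delta)$ and $(\rr'',\delta-1)$ precede $(\rr,\delta)$. So the following recursion makes sense.

\begin{definition}
\label{def:constants}
Put $T(\rr)=\sum_er_e\,e^n$ and $B(\rr,-1)=0$. Let $\delta\geq 0$. If $\rr$ has no member of degree at least $2$, put
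\[
C(\rr,\delta)=|\rr|+\delta+1,\qquad B(\rr,\delta)=1.
\]
For all other types, put
\begin{align*}
C(\rr,\delta)&=C(\rr',\delta)+1,\\
B(\rr,\delta)&=\max\bigl\{B(\rr',\delta)+T(\rr),\ B(\rr'',\delta-1)\bigr\}+C(\rr,\delta)+3|\rr''|+\delta+1.
\end{align*}
\end{definition}

\begin{theorem}
\label{thm:induction}
Let $A$ be a ring of class $(\delta,n)$, with $\delta\geq 0$. Let $F$ be a system of type $\rr$ and rank at least $B(\rr,\delta)$, and let $Z\subseteq\Aff^N$ be a constructible set of codimension at least $C(\rr,\delta)$.
\begin{enumerate}
\item[(L)] Assume that $F$ and $Z$ are given over $A$, and let $I\subseteq A$ be an ideal. Then every smooth zero over $A/I$ which avoids $Z$ lifts to a smooth zero over $A$ which avoids $Z$. In particular, such zeros over $A$ exist.
\item[(A)] Assume that $F$ and $Z$ are given over $A_g$, for some $g\in A$. Then every smooth zero over $\Ag$ is a limit of smooth zeros over $A_g$ which avoid $Z$.
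\end{enumerate}
\end{theorem}

\begin{proof}
Statement (L) is trivially true for the zero ring, so we may also use it for $\delta=-1$. Put $r=|\rr|$.

\smallskip
\emph{Linear systems.} Suppose that all members of $F$ have degree $1$. The rank is positive, so the linear part of $F$ has a right inverse $S$, and all zeros are smooth. The map $\theta(y)=y-SF(y)$ is a retraction of $\Aff^N$ onto the zeros of $F$. The point $\theta(y)$ avoids $Z$ if $y$ avoids $Z+S\Aff^r$, a set of codimension greater than $\delta$.

Given a zero $\tau$ over $\Ag$, choose $y_0\in A_g^N$ close to $\tau$ and choose $m$ large. By Lemma~\ref{lem:position}, there is $c\in k^N$ such that $y=y_0+g^mc$ avoids $Z+S\Aff^r$. Then $\theta(y)$ is close to $\theta(\tau)=\tau$. This proves (A). Applying it to the quotients of $A$, we get (L) from Lemma~\ref{lem:glue}.

\smallskip
\emph{Notation for the inductive step.} From now on $D\geq 2$, and we assume the theorem for $(\rr',\delta)$ and statement (L) for $(\rr'',\delta-1)$. We abbreviate
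\begin{gather*}
B=B(\rr,\delta),\qquad C=C(\rr,\delta),\qquad T=T(\rr),\qquad R=|\rr''|,\\
M=\max\bigl\{B(\rr',\delta)+T,\ B(\rr'',\delta-1)\bigr\},\qquad B_1=M+2R+\delta+1.
\end{gather*}
Thus $B=B_1+R+C$. By Lemma~\ref{lem:sing}, the sets $\op{Sing}F$ and $\op{Sing}\bar F$ have codimension at least $C$. We enlarge $Z$ so that it contains $\op{Sing}F$. Then every zero which avoids $Z$ is smooth. By Proposition~\ref{prop:polar}, the closed set
\[
E=\{a\in\Aff^N:\op{rk}(\bar F\cup\op{Pol}_a\bar F)<B_1\}
\]
also has codimension at least $C$.

We call a zero $v$ of $\bar F$ a \emph{good direction} if it avoids $E$. For a good direction, Lemma~\ref{lem:line} shows that both $F_v$ and $(\bar F)_v$ have type $\rr'$ and rank at least $B_1\geq B(\rr',\delta)$. Moreover, adding $\Aff^1v$ to a set of codimension at least $C$ gives a set of codimension at least $C(\rr',\delta)$.

\smallskip
\emph{Step 1: over a strongly $C_n$ field, there is a good direction which is a smooth zero of $\bar F$.} Consider the set $E_0$ of points $a$ with
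\[
\op{rk}(\bar F\cup\op{Pol}_a\bar F)<B(\rr',\delta).
\]
By Proposition~\ref{prop:polar}, it is closed, stable under scaling, and of codimension at least $B-B(\rr',\delta)-R>T$. Since $D\geq 2$, we also have $N\geq\op{rk}F>T$. The field is infinite, so there is a linear subspace of dimension $T+1$, defined over it, which meets $E_0$ at most in the origin. By the $C_n$ property, this subspace contains a nontrivial zero $v$ of $\bar F$.

The system $(\bar F)_v$ has rank at least $B(\rr',\delta)$. By (L) for $(\rr',\delta)$, it has a zero $y$ which avoids $(E\cup\op{Sing}\bar F)+\Aff^1v$. By Lemma~\ref{lem:line}, the vector $y-\bar f_1(y)v$ has the required properties.

\smallskip
\emph{Step 2: statement \textup{(A)} holds whenever there is a good direction $v$ over $A_g$.} Let $\tau$ be a smooth zero of $F$ over $\Ag$. The systems $F$ and $G=\bar F\cup\op{Pol}_v\bar F$ have rank at least $B_1$. By Proposition~\ref{prop:polar}, the set of points $a$ with $\op{rk}(G\cup\op{Pol}_aF)<M$ has codimension at least
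\[
B_1-M-R=R+\delta+1>\delta+r.
\]
By Lemma~\ref{lem:perturb}, we may assume that $\tau$ avoids this set. The system $H$ of Proposition~\ref{prop:chain}, formed over $\Ag$, then has type $\rr''$ and rank at least $M\geq B(\rr'',\delta-1)$. The ring $\Ag$ is of class $(\delta-1,n)$ by Lemma~\ref{lem:class}. So (L) for $(\rr'',\delta-1)$ gives a smooth zero $w$ of $H$ over $\Ag$.

We first approximate $w$. By Proposition~\ref{prop:chain}(1), it is a smooth zero of the system $(\bar F)_v$, which is defined over $A_g$. By (A) for $(\rr',\delta)$, it is a limit of zeros $u$ of $(\bar F)_v$ over $A_g$ which avoid $E+\Aff^1v$. The vectors
\[
w'=u-\bar f_1(u)v
\]
are good directions over $A_g$, by Lemma~\ref{lem:line}. They approach $w$, because $\bar f_1(w)=0$.

Next we approximate $\tau$. By Proposition~\ref{prop:chain}(2), it is a smooth zero of $F_w$. The coefficients of $F_w$ are polynomials in $w$. So Lemma~\ref{lem:newton} shows that $F_{w'}$ has a smooth zero $\tau'$ in any prescribed neighbourhood of $\tau$, once $w'$ is close enough to $w$. The system $F_{w'}$ is defined over $A_g$, and $w'$ is a good direction. By (A) for $(\rr',\delta)$, the point $\tau'$ is a limit of zeros $y$ of $F_{w'}$ over $A_g$ which avoid $Z+\Aff^1w'$. By Lemma~\ref{lem:line}, the vectors
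\[
y-f_1(y)w'
\]
are zeros of $F$ over $A_g$ which avoid $Z$. The pair $(y,w')$ can be taken arbitrarily close to $(\tau,w)$, and $f_1(\tau)=0$. Hence $\tau$ is a limit of these zeros.

\smallskip
\emph{Step 3: proof of \textup{(L)}.} We apply Lemma~\ref{lem:glue} to the zero scheme $Y$ of $F$, with $Y^\circ=Y\setminus\op{Sing}F$ and $U=Y\setminus Z$. Let $A'$ be a quotient of $A$, and let $\mathfrak{p}$ be a minimal prime of $A'$. Step~1 gives a good direction over $\kappa(\mathfrak{p})$ which is a smooth zero of $\bar F$. By smoothness, it lifts to a zero over the artinian ring $A'_{\mathfrak{p}}$. As $E$ is closed, this zero comes from a good direction over $A'_{g_0}$ for some $g_0\notin\mathfrak{p}$. Step~2 then applies to $A'$ and every multiple $g$ of $g_0$. This is the hypothesis of Lemma~\ref{lem:glue}.

\smallskip
\emph{Step 4: proof of \textup{(A)}.} We apply statement (L), which has just been proved, to the system $\bar F$ and the set $E$ over the ring $A_g$. This gives a good direction over $A_g$, and Step~2 finishes the proof.
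\end{proof}

\section{The Tsen--Lang theorems and examples}
\label{sec:theorems}

\subsection{Proofs of the main results}

From now on, $c_d$ denotes the constant of Proposition~\ref{prop:growth}.

\begin{proof}[Proof of Theorem~\ref{thm:systems}]
By Proposition~\ref{prop:growth}, the rank of $F$ is at least $B(\rr,\delta)$, where $\rr$ is the type of $F$. Apply Theorem~\ref{thm:induction}(L) with $Z=\emptyset$.
\end{proof}

For the application to families of hypersurfaces, we allow forms with values in an invertible module $\mathscr{L}$, i.e., elements of $\op{Sym}^d(\mathscr{P}^\vee)\otimes\mathscr{L}$. An element of $\mathscr{P}$ is unimodular if it is nonzero at every point of $\op{Spec}A$. Theorem~\ref{thm:main} is the case $\delta=n$ and $\mathscr{L}=A$ of the following statement.

\begin{theorem}
\label{thm:forms}
Let $A$ be a ring of class $(\delta,n)$, with $\delta\geq 0$. Let $f$ be a nonsingular form of degree $d$, with values in an invertible module $\mathscr{L}$, on a projective module $\mathscr{P}$ of rank
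\[
N\geq d^n+(\delta+2)^{c_d}(d-1)^n.
\]
Let $a\in\mathscr{L}$. Then $f(y)=a$ has a unimodular solution, and every unimodular solution over a quotient of $A$ lifts to a unimodular solution over $A$.
\end{theorem}

\begin{proof}
Let $Y$ be the scheme of solutions. It is closed in an affine space over $A$, because $\mathscr{P}$ is a direct summand of a free module. Let $U=Y^\circ$ be the complement in $Y$ of the zero section. It is smooth over $A$, since $f$ is nonsingular.

Let $A'$ be a quotient of $A$ with a minimal prime $\mathfrak{p}$. Choose $g_0\notin\mathfrak{p}$ such that $\mathscr{P}$ and $\mathscr{L}$ become free over $A'_{g_0}$. Over this ring, $f-a$ is a system of type $\mathbf{e}_d$ whose smooth zeros are exactly the points of $U$. Its rank is $N$, and $N\geq B(\mathbf{e}_d,\delta)$ by Proposition~\ref{prop:growth}. Changes of coordinates are continuous, so Theorem~\ref{thm:induction}(A) verifies the hypothesis of Lemma~\ref{lem:glue}. That lemma gives both claims.
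\end{proof}

\subsection{Consequences}

In this subsection, $k$ is algebraically closed and $A$ is a ring as in Theorem~\ref{thm:main}. We put $X=\op{Spec}A$, and $\mathbb{P}(\mathscr{P})$ denotes the bundle of lines in a projective module $\mathscr{P}$ of rank $N$.

\begin{proposition}
\label{prop:sections}
Let $N\geq N(d,n)$, and let $\mathcal{H}\subseteq\mathbb{P}(\mathscr{P})$ be a smooth family of hypersurfaces of degree $d$ over $X$. Then every line bundle on $X$ is the tautological line bundle of a section of $\mathcal{H}\to X$. A section over a closed subscheme $X'$ extends to $X$ if and only if its tautological line bundle extends to $X$.
\end{proposition}

\begin{proof}
The family is defined by a nonsingular form with values in some invertible module $\mathscr{L}$. For a line bundle $\mathscr{M}$, this form induces a nonsingular form on $\mathscr{P}\otimes\mathscr{M}^{-1}$ with values in $\mathscr{L}\otimes\mathscr{M}^{-d}$. A unimodular zero of the induced form is the same as a section of $\mathcal{H}$, together with an isomorphism of its tautological line bundle with $\mathscr{M}$. The same description holds over $X'$. So the existence and extension statements follow from Theorem~\ref{thm:forms}. The condition on the line bundle is clearly necessary.
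\end{proof}

Let $A[\Delta^j]=A[t_0,\dots,t_j]/(\sum t_i-1)$ be the usual simplicial ring.

\begin{proposition}
\label{prop:homotopy}
Let $f$ be a nonsingular form of degree $d$ on $\mathscr{P}$, let $a\in A$ and let $m\geq 0$. If $N\geq N(d,n+m+1)$, then the simplicial set of unimodular solutions of $f(y)=a$ over $A[\Delta^\bullet]$ is $m$-connected. Moreover, any two of its vertices are joined by a single edge.
\end{proposition}

\begin{proof}
A map from $\partial\Delta^j$ to this simplicial set is a unimodular solution over $A[\Delta^j]/(t_0\cdots t_j)$. For $j\leq m+1$, it extends to $\Delta^j$ by Theorem~\ref{thm:main}, applied to $A[\Delta^j]$. The case $j=1$ is the second claim. It also follows that the $(m+1)$-coskeleton is a contractible Kan complex. This complex has the same $(m+1)$-skeleton as the given simplicial set, which gives the first claim.
\end{proof}

The next result shows that isotropic summands of any fixed rank can be split off without changing the leading term of the bound.

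\begin{proposition}
\label{prop:summand}
There is a constant $c'_d$ with the following property. Let $m\geq 1$, and let $f$ be a nonsingular form of degree $d$ on $\mathscr{P}$, where
\[
N\geq d^n+(n+m+1)^{c'_d}(d-1)^n.
\]
Then $\mathscr{P}$ has a free direct summand of rank $m$ on which $f$ vanishes identically.
\end{proposition}

\begin{proof}
Choose $\mathscr{Q}$ such that $\mathscr{P}\oplus\mathscr{Q}$ is free. Let $F_1$ be the system which consists of the composition of $f$ with the projection to $\mathscr{P}$. It has rank $N$. Consider the types $\rr_j=(1+\partial)^{j-1}\mathbf{e}_d$ for $1\leq j\leq m+1$. Each has exactly one member of degree $d$, and $|\rr_j|$ is bounded by a polynomial in $m$ because $\partial^d=0$. Let $B$, $C$ and $R$ be the maxima of $B(\rr_j,n)$, $C(\rr_j,n)$ and $|\rr_j|$. By Proposition~\ref{prop:growth}, a suitable choice of $c'_d$ ensures that $N\geq B+m(C+R)$.

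Let $j\leq m$. Suppose that we have vectors $v_1,\dots,v_{j-1}$ and a homogeneous system $F_j$ of type $\rr_j$ and rank at least $N-(j-1)(C+R)$. By Proposition~\ref{prop:polar}, the points $a$ with
\[
\op{rk}(F_j\cup\op{Pol}_aF_j)<N-j(C+R)
\]
form a set of codimension at least $C$. The span of $\mathscr{Q}$ and $v_1,\dots,v_{j-1}$ also has codimension at least $C$. Theorem~\ref{thm:induction}(L) gives a zero $v_j$ of $F_j$ which avoids both sets. Put $F_{j+1}=F_j\cup\op{Pol}_{v_j}F_j$.

If $y$ is a zero of $F_{j+1}$ over any $A$-algebra, then $y+tv_j$ is a zero of $F_j$ for every $t$. Hence $F_1(\sum t_jv_j)=0$ identically. The projections of $v_1,\dots,v_m$ to $\mathscr{P}$ are linearly independent at every point of $X$, so they span the required summand.
\end{proof}

\subsection{Examples}

The first example shows that the leading term $d^n$ cannot be lowered.

\begin{example}
\label{ex:sharp}
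Over $A=k[x_1^{\pm1},\dots,x_n^{\pm1}]$, consider the form
\[
f=\sum_{\varepsilon\in\{0,\dots,d-1\}^n}x^\varepsilon y_\varepsilon^d
\]
in $d^n$ variables. It is nonsingular, since its coefficients are units. For any monomial order, the leading exponent of a nonzero term $x^\varepsilon y_\varepsilon^d$ is congruent to $\varepsilon$ modulo $d$. So the leading terms cannot cancel, and $f$ has no nontrivial zero.
\end{example}

The second example shows that, unlike over fields, some hypothesis on the singularities is needed.

\begin{example}
\label{ex:singular}
Let $m$ be a positive integer which is not divisible by $d$. Over $A=k[s,t]$, consider the form
\[
f=y^d+\sum_{i=0}^ms^it^{m-i}z_i^d
\]
in $m+2$ variables. It is nonzero at every point of the plane, and it is nonsingular where $st\neq 0$. For $m+2>d^2$, it has nontrivial zeros by the Tsen--Lang theorem.

However, every zero vanishes at the origin. If some $z_i(0,0)$ were nonzero, the sum would vanish to order exactly $m$ at the origin. This is impossible, since the order of $y^d$ is infinite or divisible by $d$. So all $z_i$ vanish at the origin, and then so does $y$. Thus $f$ has no unimodular zero, even over the local ring at the origin.
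\end{example}

\appendix
\section{On the growth of the constants}
\label{sec:constants}

We estimate the numbers in Definition~\ref{def:constants}. The point is that $\partial$ is nilpotent, so the number of auxiliary equations grows only polynomially along the recursion.

\begin{proposition}
\label{prop:growth}
There is a positive integer $c_d$, depending only on $d$, such that for all $n,\delta\geq 0$ and all types $\rr=(r_1,\dots,r_d)$ with $|\rr|\geq 1$, we have
\begin{align*}
C(\rr,\delta)&\leq(|\rr|+\delta+1)^{c_d},\\
B(\rr,\delta)&\leq\binom{r_d+1}{2}d^n+(|\rr|+\delta+1)^{c_d}(d-1)^n.
\end{align*}
\end{proposition}

\begin{proof}
We write $\Pi$ for any quantity which is bounded by a polynomial in $|\rr|+\delta+1$ whose coefficients are nonnegative and depend only on $d$. Since $|\rr|+\delta+1\geq 2$, such a quantity is bounded by a fixed power of $|\rr|+\delta+1$.

For linear types we have $C(\rr,\delta)\leq\Pi$ and $B(\rr,\delta)=1$. We prove by induction on $D$, for $2\leq D\leq d$, that types with all degrees at most $D$ satisfy
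\[
C(\rr,\delta)\leq\Pi,\qquad B(\rr,\delta)\leq\binom{r_D+1}{2}D^n+\Pi\cdot(D-1)^n.
\]
By the induction hypothesis, or by the linear case if $D=2$, types with all degrees less than $D$ satisfy $C\leq\Pi$ and $B\leq\Pi\cdot(D-1)^n$.

Start from $(\rr,\delta)$ and apply, in any order, moves of the two kinds
\[
(\mathbf{s},\epsilon)\mapsto(\mathbf{s}',\epsilon)\qquad\text{and}\qquad(\mathbf{s},\epsilon)\mapsto(\mathbf{s}'',\epsilon-1).
\]
Stop as soon as $s_D=0$ or $\epsilon=-1$. The number of moves is at most $m=r_D+\delta+1$. Every type $\mathbf{s}$ which occurs is bounded, entry by entry, by
\[
(1+2\partial)^m\rr=\sum_{j<D}\binom{m}{j}2^j\partial^j\rr.
\]
Hence $|\mathbf{s}|\leq\Pi$, and also $|\mathbf{s}''|\leq\Pi$.

Using only moves of the first kind, we find $C(\rr,\delta)=r_D+C(\mathbf{s},\delta)$, where all degrees in $\mathbf{s}$ are less than $D$. This proves the estimate for $C$.

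For $B$, choose at each stage the move which realizes the maximum in Definition~\ref{def:constants}. Then $B(\rr,\delta)$ is the sum of three contributions.
\begin{itemize}
\item The value of $B$ at the last pair is at most $\Pi\cdot(D-1)^n$.
\item Each move contributes $C(\mathbf{s},\epsilon)+3|\mathbf{s}''|+\epsilon+1\leq\Pi$.
\item Each move of the first kind contributes, in addition,
\[
T(\mathbf{s})\leq s_DD^n+\Pi\cdot(D-1)^n.
\]
\end{itemize}
A move of the first kind lowers $s_D$ by one, and a move of the second kind preserves it. So the coefficients of $D^n$ add up to at most $1+2+\dots+r_D$. There are at most $m\leq\Pi$ moves, and the estimate for $B$ follows.
\end{proof}

\end{document}
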